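# Principal components with outliers: Regularized outlyingness, computation and a sharp threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Principal component analysis with outliers asks for the $k$-dimensional subspace that best fits a dataset after $m$ observations are discarded. The problem is NP-hard to approximate within any factor, so algorithms are allowed a larger dimension $r$ and a larger number $s$ of discarded observations. Existing worst-case guarantees deteriorate with the conditioning of the data. We show that whenever $k/r+m/s<1$, a polynomial-time algorithm attains a squared error no larger than the optimal one, for arbitrary data in a Hilbert space. Under a variant of the Unique Games Conjecture, no finite approximation factor is possible on the other side of this threshold. The algorithm uses a projection outlyingness whose scale is bounded from below, as in the regularized projection depth for functional data. In the same range of parameters we obtain constant factors for all $\ell_p$ errors. This gives worst-case robust subspace recovery with an error linear in the noise level.

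## 1. Introduction: Trimmed principal components

Principal components are the standard tool of dimension reduction for multivariate and functional data, and a single outlying observation can ruin them. A classical remedy is to fit the subspace to the best part of the sample only (Maronna, 2005). For $x_1,\dots,x_n$ in a real Hilbert space $\mathbb H$ and $S\subseteq\{1,\dots,n\}$, put

$$
E_k(S)=\min_{\dim U\le k}\ \sum_{i\notin S}\operatorname{dist}(x_i,U)^2,
\qquad
\mathrm{OPT}(k,m)=\min_{|S|\le m}E_k(S),
$$

where $U$ ranges over linear subspaces. Given $S$, the best subspace is found by ordinary principal component analysis. The difficulty lies in choosing $S$.

It is NP-hard to decide whether $\mathrm{OPT}(k,m)=0$ (Khachiyan, 1995). One therefore looks for a set $S$ of $s\ge m$ observations such that $E_r(S)$ is comparable with $\mathrm{OPT}(k,m)$ for some $r\ge k$. How large must $r$ and $s$ be for this to be possible in polynomial time? The known answers are partial.

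- **Structured data.** Many methods recover a subspace under incoherence, general position or distributional assumptions (Xu et al., 2012; Hardt and Moitra, 2013; Zhang, 2016). See Lerman and Maunu (2018) for a survey.
- **Small dimension.** There are exact algorithms for fixed ambient dimension (Simonov et al., 2019) and approximation schemes for fixed $k$ (Dahiya et al., 2021).
- **Arbitrary data, squared error.** Bhaskara and Kumar (2018) attain $(1+\varepsilon)\mathrm{OPT}(k,m)$. Their dimension grows with the logarithm of a condition number, which compares the size of the data with the optimal error. Deshpande and Pratap (2021) assume that the inliers account for a given fraction of the total error of the optimal subspace.
- **Arbitrary data, maximal error.** Gao et al. (2025) consider $n$ unit vectors in $\mathbb R^d$, of which $(1-\alpha)n$ lie within $\varepsilon_*$ of a subspace of dimension $(1-8\gamma)d$. They find a subspace of dimension $(1-\gamma)d$ that is within $\varepsilon_*^{\gamma/4}$ of all but $O(\alpha n/\gamma)$ of the vectors.

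To our knowledge, it was open whether any constant factor can be achieved for arbitrary data with $r=O(k)$ and $s=O(m)$.

Our approach is related to the regularized projection depth of Bočinec, Nagy and Yeon (2026a,b). The Stahel–Donoho outlyingness of a point is its largest standardized projection. In infinite dimension it degenerates, because of directions of arbitrarily small scale. Those authors admit only directions whose scale is at least $\beta$, interpret this as an effective dimension reduction, and tune $\beta$ by a quantile. We also place a lower bound on the scale and tune it by an order statistic. We measure scale by a weighted second moment, and we raise small scales to $\beta$ instead of deleting their directions.

**Definition (Weighted regularized outlyingness).** For $u\in(0,1]^n$ and $\beta>0$, let $C=\sum_i u_i\,x_i\otimes x_i$. Let $C_\beta$ be obtained from $C$ by replacing each eigenvalue $\lambda$ with $\max(\lambda,\beta^2)$. The *outlyingness* of $x$ and the *leverage* of $x_i$ are

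$$
O_\beta(x)=\sup_{\|v\|=1}\frac{|\langle x,v\rangle|}{\langle v,C_\beta v\rangle^{1/2}}=\langle x,C_\beta^{-1}x\rangle^{1/2},
\qquad
\ell_i=u_i\,O_\beta(x_i)^2 .
$$

Our main result states that a trimming rule built from these quantities loses nothing in the error.

**Theorem 1.** *There is a deterministic algorithm that takes the rational Gram matrix of $x_1,\dots,x_n$, integers $r,s\ge1$ and $\varepsilon\in(0,1]$. In time polynomial in the input size and $1/\varepsilon$, it returns a set $S$ with $|S|\le s$ such that*

$$
E_r(S)\le \mathrm{OPT}(k,m)\qquad\text{for all integers }k,m\ge0\text{ with }\ \frac kr+\frac ms<1 .
$$

*For $k/r+m/s=1$, the same set satisfies $E_r(S)\le(1+\varepsilon)\mathrm{OPT}(k,m)$.*

For example, $2k+1$ components and $2m$ discarded observations always match the optimum. If only $\lceil(1+\delta)m\rceil$ observations may be discarded, any $r>(1+1/\delta)k$ suffices. The outliers may form a majority. An unknown center is handled by replacing $k$ with $k+1$, since an affine $k$-flat lies in a linear subspace of dimension $k+1$.

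Several ingredients have precedents.

- When $\mathrm{OPT}(k,m)=0$, the trade-off in Theorem 1 follows by minimizing the submodular function $S\mapsto\operatorname{rank}\{x_i:i\notin S\}+(r/s)|S|$. This is a standard Lagrangian argument; compare Hayrapetyan et al. (2005). It gives no information about noisy data.
- Capping leverages by reweighting underlies M-estimators of scatter (Maronna, 1976; Tyler, 1987) and the sampling theory of Cohen et al. (2015).
- Convex programs in the logarithms of the weights are used to find the radial isotropic position (Barthe, 1998; Hardt and Moitra, 2013).

The new step is to combine a hard lower bound on the scale with a choice of $\beta$ at which $s$ leverages reach their cap. This yields the factor one.

Section 2 identifies the weights and the value of $\beta$ that we need, and Section 3 shows how to compute them. Section 4 treats other error criteria and robust subspace recovery. Section 5 shows that the threshold is sharp. All proofs are collected in Section S.1.

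### Notations

Operators act on the span of the data, whose dimension is $d\le n$. We write $I$ for the identity, $\preceq$ for the positive semidefinite order and $\|\cdot\|_F$ for the Frobenius norm. The eigenvalues of $C$ are $\lambda_1\ge\dots\ge\lambda_d$. We assume $r<d$ and $s<n$, since otherwise the error zero is attained trivially. After rescaling, the Gram matrix has integer entries, and $B\ge1$ denotes its largest diagonal entry.

## 2. Selection of weights and regularization parameter

The sum of the leverages is $\sum_j\min(1,\lambda_j/\beta^2)$, an effective dimension at scale $\beta$. Observations close to a low-dimensional subspace can account for only a small part of it, wherever the other observations lie. The following lemma makes this precise. It is a version of the bound on sums of ridge leverage scores of Cohen et al. (2017).

**Lemma 2.** *Let $w_1,\dots,w_n\ge0$, $C=\sum_iw_i\,x_i\otimes x_i$ and $\mu>0$. Let $M$ be positive definite, with $M^{1/2}CM^{1/2}\preceq I$ and $M\preceq\mu^{-1}I$. Then for every index set $J$ and every subspace $U$,*

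$$
\sum_{i\in J}w_i\langle x_i,Mx_i\rangle\le\dim U+\frac1\mu\sum_{i\in J}w_i\operatorname{dist}(x_i,U)^2 .
$$

Put $\tau=r/s$, and suppose that no leverage exceeds $\tau$. Then the $m$ outliers contribute at most $m\tau$. By Lemma 2, the total leverage is at most

$$
k+m\tau+\mathrm{OPT}(k,m)/\beta^2 .
$$

The condition $k/r+m/s\le1$ says exactly that $k+m\tau\le r$. Discarding $s$ observations of leverage $\tau$ removes a total of $r$, and leaves at most $\mathrm{OPT}(k,m)/\beta^2$. This suggests the next definition, in which $h$ allows for numerical error.

**Definition (Balanced triple).** Let $0\le h\le1/(4n^2)$. A triple $(u,\beta,S)$ with $|S|=s$ is *$h$-balanced* if:

- **(B1)** $\ell_i\le(1+h)\tau$ for all $i$;
- **(B2)** $u_i\ge1/(1+h)$ for all $i\notin S$;
- **(B3)** either $\lambda_{r+1}>\beta^2$, or $\ell_i\ge(1-h)\tau$ for all $i\in S$ and for at least one $i\notin S$.

**Theorem 3.** *Let $(u,\beta,S)$ be $h$-balanced. If $k/r+m/s<1$, then $E_r(S)\le\mathrm{OPT}(k,m)$. If $k/r+m/s=1$, then $E_r(S)\le(1+5nh)\,\mathrm{OPT}(k,m)$.*

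The form of the regularization matters here. On the principal directions of scale at most $\beta$, the operator $\beta^2C_\beta^{-1}$ is exactly the identity. Leverages therefore dominate squared residuals without any loss. The ridge regularization $C+\beta^2I$ does not have this property.

## 3. Computation of a balanced triple

Write $u_i=e^{-z_i}$ with $z\in[0,\infty)^n$, and $\beta^2=e^{-t}$ with $t\in\mathbb R$. Let $g(\lambda)=\lambda$ for $0\le\lambda\le1$ and $g(\lambda)=1+\log\lambda$ for $\lambda\ge1$. Define

$$
F(t,z)=\operatorname{tr}g\Big(\sum_ie^{t-z_i}\,x_i\otimes x_i\Big)+\tau\sum_iz_i,
\qquad
F_*(t)=\min_{z\ge0}F(t,z).
$$

**Lemma 4.** *The function $F$ is jointly convex. Its partial derivatives are $\partial F/\partial z_i=\tau-\ell_i$ and $\partial F/\partial t=\sum_i\ell_i$, and $0\le\ell_i\le1$ for all $i$.*

**Lemma 5.** *Let $0<h\le1$ and $\zeta=\tau h^2/4$. Suppose that $z\ge0$ and $F(t,z)\le F_*(t)+\zeta$. Then $\ell_i\le(1+h)\tau$ for all $i$, and $\ell_i\ge(1-h)\tau$ whenever $z_i\ge h/2$.*

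The term $\tau\sum_iz_i$ acts as a lasso penalty. For large $\beta$, no observation is downweighted. We decrease $\beta$ until more than $s$ observations are about to be downweighted. With $h=\varepsilon/(4n^2)$ and $\zeta=\tau h^2/4$, the algorithm of Theorem 1 has three steps.

1. Let $t_0=\lfloor\log(\tau/(2B))\rfloor$, and let $t_1$ be the least integer with $2ne^{-t_1}<(nB)^{-n}$. Take an equispaced grid on $[t_0,t_1]$ of mesh at most $\zeta/(2n)$.
2. At each grid point, compute a rational $z(t)\ge0$ with $F(t,z(t))\le F_*(t)+\zeta/2$. Extend $z(\cdot)$ to $[t_0,t_1]$ by linear interpolation.
3. Stop at the first $t$ at which at least $s+1$ coordinates of $z(t)$ are at least $h/2$, or at $t_1$ if there is no such $t$. Return the set $S$ of indices of the $s$ largest coordinates.

The algorithm does not use $k$ or $m$. It accesses the data only through inner products, so it applies directly to functional data and to kernel principal components. We have not tried to optimize its running time.

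## 4. Other error criteria and robust subspace recovery

For $p\in[1,\infty]$, let $\mathrm{OPT}_p(k,m)$ be the minimum of $\|(\operatorname{dist}(x_i,U))_{i\notin S}\|_p$ over $\dim U\le k$ and $|S|\le m$. In the range of parameters of Theorem 1, a constant factor is attainable for every $p$.

**Theorem 6.** *Let $p\ge1$ be rational or infinite, let $\xi\in(0,1)$, and let $k,m,r,s$ satisfy $\Delta=1-k/r-m/s>0$. In time polynomial in the input size and $\log(1/\xi)$, one can find a subspace $V$ and a set $S$ with $\dim V\le r$, $|S|\le s$ and*

$$
\big\|(\operatorname{dist}(x_i,V))_{i\notin S}\big\|_p\le6\,(8/\Delta)^{1+1/p}\,\mathrm{OPT}_p(k,m)+\xi .
$$

The proof applies Lemma 2 to a regularized M-estimator of scatter, of the kind studied by Wiesel (2012) and Ollila and Tyler (2014). We do not claim that the dependence on $\Delta$ is optimal.

The case $p=\infty$ is robust subspace recovery. In the setting of Gao et al. (2025), and ignoring integer parts, take

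$$
k=(1-8\gamma)d,\qquad r=(1-\gamma)d,\qquad m=\alpha n,\qquad s=\alpha n/\gamma .
$$

Then $\Delta\ge6\gamma$, so all but $\alpha n/\gamma$ observations lie within $8\varepsilon_*/\gamma+\xi$ of $V$. This replaces $\varepsilon_*^{\gamma/4}$ by a bound linear in the noise level $\varepsilon_*$, and the observations need not have unit length.

## 5. Sharpness of the threshold

Our lower bound is conditional on the following assumption.

**(H)** *For all $\theta,\eta\in(0,1)$, no polynomial-time algorithm distinguishes the following two kinds of bipartite graphs with sides $L$ and $R$.*

- *Yes: some $A\subseteq L$ with $|A|\ge(\theta-\eta)|L|$ has at most $(\theta+\eta)|R|$ neighbors.*
- *No: every $A\subseteq L$ with $|A|\ge\eta|L|$ has more than $(1-\eta)|R|$ neighbors.*

Assumption (H) follows from $\mathrm P\ne\mathrm{NP}$ and the variant of the Unique Games Conjecture introduced by Bansal and Khot (2009). Under that conjecture, they prove that for every integer $Q\ge2$ and every $\delta>0$ it is NP-hard to distinguish two cases; see also the formulation in Bazzi and Norouzi-Fard (2015).

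- In the first case, the sides contain disjoint parts $L_1,\dots,L_Q$ and $R_1,\dots,R_Q$, each of relative size at least $(1-\delta)/Q$, with no edge between $L_i$ and $R_j$ for $j<i$.
- In the second case, any subset of $L$ and any subset of $R$ of relative size at least $\delta$ are joined by an edge.

To obtain (H), take $Q$ large, $\delta$ small and $A=L_j\cup\dots\cup L_Q$ for a suitable $j$.

**Theorem 7.** *Assume (H), and let $a,b\ge1$ be constants with $1/a+1/b>1$. Then no polynomial-time algorithm distinguishes instances with $\mathrm{OPT}(k,m)=0$ from instances with $\mathrm{OPT}(\lceil ak\rceil,\lceil bm\rceil)>0$.*

The reduction encodes sets of vertices by coordinate subspaces, following Hardt and Moitra (2013). Together, Theorems 1 and 7 determine the approximability of the problem when $k$ and $m$ are enlarged by constant factors $a$ and $b$.

| Regime | Factor in the squared error attainable in polynomial time |
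|---|---|
| $1/a+1/b<1$ | $1$ |
| $1/a+1/b=1$ | $1+\varepsilon$, for every $\varepsilon>0$ |
| $1/a+1/b>1$ | no finite factor, assuming (H) |

Since Theorem 7 concerns exact fits, the last line applies to every $\ell_p$ error as well.

## S.1. Proofs of theoretical results

**Proof of Lemma 2.** Projecting $U$ onto the span of the data increases neither its dimension nor its distances to the data. We may therefore assume that $U$ lies in this span. Let $P$ be the orthogonal projection onto $M^{1/2}U$. Then

$$
\sum_{i\in J}w_i\|PM^{1/2}x_i\|^2\le\operatorname{tr}\big(PM^{1/2}CM^{1/2}\big)\le\dim U .
$$

For each $i$,

$$
\|(I-P)M^{1/2}x_i\|^2=\min_{y\in U}\|M^{1/2}(x_i-y)\|^2\le\mu^{-1}\operatorname{dist}(x_i,U)^2 .
$$

The claim follows because $\langle x_i,Mx_i\rangle=\|PM^{1/2}x_i\|^2+\|(I-P)M^{1/2}x_i\|^2$. ∎

**Proof of Theorem 3.** Write $\mathrm{OPT}=\mathrm{OPT}(k,m)$ and $\Delta=1-k/r-m/s\ge0$. Let $V$ be spanned by $r$ leading eigenvectors of $C$, and put

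$$
\mu=\max(\beta^2,\lambda_{r+1}),\qquad
\Lambda=\sum_j\min(\mu,\lambda_j),\qquad
W=\sum_{i\notin S}u_i\operatorname{dist}(x_i,V)^2 .
$$

By (B2) and the choice of $V$,

$$
E_r(S)\le(1+h)W,\qquad W\le\sum_{j>r}\lambda_j\le n\mu. \tag{S.1}
$$

*Upper bound on $\Lambda$.* Let $M=C_{\sqrt\mu}^{-1}$. This operator satisfies the assumptions of Lemma 2 with $w=u$, and

$$
\sum_iu_i\langle x_i,Mx_i\rangle=\operatorname{tr}(MC)=\Lambda/\mu .
$$

The operators $M$ and $C_\beta^{-1}$ have the same eigenvectors, and $\mu\ge\beta^2$. Hence $M\preceq C_\beta^{-1}$, and by (B1) each term of the sum is at most $(1+h)\tau$.

Use this bound for the at most $m$ observations discarded by an optimal solution. Use Lemma 2, with $u_i\le1$, for the others. We obtain

$$
\Lambda\le\mu\big(k+(1+h)m\tau\big)+\mathrm{OPT}\le(1-\Delta+h)\,r\mu+\mathrm{OPT}, \tag{S.2}
$$

because $k+m\tau=(1-\Delta)r$ and $m\tau\le r$.

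*Lower bounds on $\Lambda$.* We claim that

$$
\Lambda\ge W+(1-h)r\mu
\qquad\text{and}\qquad
\Lambda\ge(1-h)(1+1/n)\,r\mu. \tag{S.3}
$$

Suppose first that $\lambda_{r+1}>\beta^2$. Then $\mu=\lambda_{r+1}$ and $\Lambda=r\mu+\sum_{j>r}\lambda_j$. The last sum is at least $W$, and also at least $\mu\ge r\mu/n$. This gives (S.3).

Suppose next that $\lambda_{r+1}\le\beta^2$. Then $\mu=\beta^2$ and $\Lambda=\mu\sum_i\ell_i$. The positive operator $\mu C_\beta^{-1}$ is the identity on $V^\perp$, so $\mu\ell_i\ge u_i\operatorname{dist}(x_i,V)^2$. Sum this over $i\notin S$, and apply (B3) to $i\in S$. Since $s\tau=r$, we get the first inequality in (S.3). By (B3), we also have $\Lambda\ge(1-h)(s+1)\tau\mu=(1-h)(1+1/s)r\mu$, which gives the second.

*Conclusion.* Combining (S.2) with the first inequality in (S.3),

$$
W\le\mathrm{OPT}-(\Delta-2h)\,r\mu. \tag{S.4}
$$

If $\Delta>0$, then integrality gives $\Delta\ge1/(rs)\ge n^{-2}\ge4h$. Using (S.1),

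$$
(\Delta-2h)r\mu\ge\frac{\Delta r\mu}2\ge\frac\mu{2n}\ge\frac W{2n^2}\ge hW .
$$

Thus $E_r(S)\le(1+h)W\le\mathrm{OPT}$.

If $\Delta=0$, then (S.2) and the second inequality in (S.3) give $\mathrm{OPT}\ge(1/n-3h)r\mu\ge r\mu/(2n)$. Here we used $n\ge2$ and $h\le1/(4n^2)$. By (S.4), $W\le(1+4nh)\mathrm{OPT}$. Finally, $(1+h)(1+4nh)\le1+5nh$. ∎

**Proof of Lemma 4.** The function $g$ is continuously differentiable, with $g'(\lambda)=1/\max(\lambda,1)$. Hence the gradient of $A\mapsto\operatorname{tr}g(A)$ at $A=C/\beta^2$ is $\beta^2C_\beta^{-1}$, and the chain rule gives the partial derivatives. The bound $\ell_i\le1$ follows from $u_i\,x_i\otimes x_i\preceq C\preceq C_\beta$.

For convexity, let $A(y)=\sum_ie^{y_i}x_i\otimes x_i$ have eigenvalues $\nu_1\ge\dots\ge\nu_d>0$. It suffices to show that $\operatorname{tr}g(A(y))$ is convex in $y\in\mathbb R^n$. Put $\pi_j(y)=\log(\nu_1\cdots\nu_j)$ and $\pi_0=0$. Direct integration shows that

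$$
g(\nu)=\int_{-\infty}^0(\log\nu-c)_+\,e^c\,dc\qquad\text{for }\nu>0 .
$$

Consequently,

$$
\operatorname{tr}g(A(y))=\int_{-\infty}^0\max_{0\le j\le d}\big(\pi_j(y)-jc\big)\,e^c\,dc .
$$

It remains to prove that each $\pi_j$ is convex. The product $\nu_1\cdots\nu_j$ is the maximum of $\det(Q^*A(y)Q)$ over linear isometries $Q$ from $\mathbb R^j$ into the span of the data. By the Cauchy–Binet formula,

$$
\det(Q^*A(y)Q)=\sum_{|J|=j}\exp\Big(\sum_{i\in J}y_i\Big)\det\big((Q^*x_i)_{i\in J}\big)^2 .
$$

The logarithm of this sum is convex in $y$, and so is its maximum over $Q$. ∎

**Proof of Lemma 5.** Since $g$ is concave, $A\mapsto\operatorname{tr}g(A)$ is concave on positive semidefinite operators and lies below its tangents. Replacing $z_i$ by $z_i-\sigma$ adds $(e^\sigma-1)u_i\,x_i\otimes x_i$ to $C$. It therefore increases $F$ by at most $(e^\sigma-1)\ell_i-\tau\sigma$. The change is feasible when $\sigma\le z_i$, so near-minimality gives

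$$
(e^\sigma-1)\ell_i\ge\tau\sigma-\zeta\qquad\text{for all }\sigma\le z_i .
$$

Put $\eta=h/2\le1/2$, so that $\zeta=\tau\eta^2$. The choice $\sigma=-\eta$ yields

$$
\ell_i\le\frac{\tau(\eta+\eta^2)}{1-e^{-\eta}}\le\tau\,\frac{1+\eta}{1-\eta/2}\le(1+h)\tau .
$$

If $z_i\ge\eta$, the choice $\sigma=\eta$ yields

$$
\ell_i\ge\frac{\tau(\eta-\eta^2)}{e^\eta-1}\ge\tau\,\frac{1-\eta}{1+\eta}\ge(1-h)\tau .\qquad∎
$$

**Proof of Theorem 1.** *The path is nearly optimal.* By Lemma 4, $F_*$ is $n$-Lipschitz. Let $t$ lie between consecutive grid points $t'$ and $t''$. By joint convexity,

$$
F(t,z(t))\le\max\{F_*(t'),F_*(t'')\}+\zeta/2\le F_*(t)+\zeta .
$$

Lemma 5 thus applies along the entire path. In particular, (B1) holds at every $t$.

At $t_0$ we have $\ell_i\le e^{t_0}B\le\tau/2<(1-h)\tau$. By Lemma 5, all coordinates of $z(t_0)$ are smaller than $h/2$.

*The stopping point.* Suppose that at some $t$ at least $s+1$ coordinates are at least $h/2$. At the first such $t$, the $(s+1)$-th largest coordinate equals $h/2$, by continuity. For $i\notin S$ we get $u_i\ge e^{-h/2}\ge1/(1+h)$, which is (B2). Lemma 5, applied to the $s+1$ largest coordinates, gives (B3). The claim follows from Theorem 3, since $5nh\le\varepsilon$.

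Otherwise the algorithm stops at $t_1$, where $z_i<h/2$ for all $i\notin S$. Again (B1) and (B2) hold. If $\lambda_{r+1}>\beta^2$, then (B3) holds and Theorem 3 applies. If $\lambda_{r+1}\le\beta^2$, then

$$
E_r(S)\le(1+h)\sum_{j>r}\lambda_j\le2ne^{-t_1}<(nB)^{-n}.
$$

Now $E_r(S)$ is a sum of eigenvalues of the integer Gram matrix of $\{x_i:i\notin S\}$. The product of the nonzero eigenvalues of this matrix is a positive integer, and each of them is at most $nB$. Hence each of them is at least $(nB)^{-n}$. We conclude that $E_r(S)=0$.

*Running time.* The numbers $|t_0|$, $t_1$ and $1/\zeta$, and hence the size of the grid, are polynomial in $n$, $\log B$ and $1/\varepsilon$. A minimizer of $F(t,\cdot)$ satisfies

$$
\tau\sum_iz_i\le F(t,0)\le n\big(1+t_1+\log(nB)\big).
$$

Step 2 therefore minimizes a convex function, with partial derivatives bounded by $n$, over a box of polynomial size and to inverse polynomial accuracy. The projected subgradient method does this in polynomially many steps, and it tolerates inverse polynomial errors in the gradients and iterates.

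To evaluate the gradient, let $K$ be the matrix with entries $e^t\sqrt{u_iu_j}\,\langle x_i,x_j\rangle$. By the singular value decomposition, $\ell_i$ is the $i$-th diagonal entry of the matrix obtained by truncating the eigenvalues of $K$ at $1$. This truncation is $1$-Lipschitz in the Frobenius norm, so polynomially many bits suffice. Step 3 compares affine functions with rational coefficients. ∎

**Proof of Theorem 6.** Let $p_0=\lceil\log(8n^3)\rceil$, and suppose first that $p\le p_0$. Zero observations lie in every subspace and are omitted from the sums below. Put

$$
\eta=\Delta/8\ge1/(8n^2),\qquad \kappa=(1-2\eta)r/s .
$$

For a parameter $T>0$, define

$$
\varphi(q)=\min\{1,(q/T^2)^{p/2}\},\qquad
\rho(q)=\kappa\int_0^q\varphi(y)\,\frac{dy}y .
$$

For positive definite $M$, let $q_i=\langle x_i,Mx_i\rangle$, $w_i=\kappa\varphi(q_i)/q_i$ and $C=\sum_iw_i\,x_i\otimes x_i$. Set

$$
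\Psi(M)=\sum_i\rho(q_i)+\operatorname{tr}M-\log\det M-d\ \ge0,
\qquad
\Gamma=M^{1/2}CM^{1/2}+M-I .
$$

*Step 1: finding $M$ with $\|\Gamma\|_F\le\eta$.* Start from $M=I$, where

$$
\Psi(I)\le n\kappa\big(2+\max\{0,\log(B/T^2)\}\big).
$$

Suppose that $\Psi(M)\le\Psi(I)$ and $\|\Gamma\|_F>\eta$. Let $A=\Gamma/\|\Gamma\|_F$ and $M_\sigma=M^{1/2}e^{-\sigma A}M^{1/2}$. The function $f(\sigma)=\Psi(M_\sigma)$ has $f'(0)=-\|\Gamma\|_F$. We bound the Lipschitz constant of $f'$ on $[0,1]$ term by term.

- The function $\sigma\mapsto\log\langle x_i,M_\sigma x_i\rangle$ has first and second derivatives bounded by $1$ in absolute value. The function $a\mapsto\varphi(e^a)$ is bounded by $1$ and is $(p/2)$-Lipschitz. Each term $\rho(q_i)$ thus contributes at most $\kappa(1+p/2)$.
- The trace contributes at most $e\operatorname{tr}M$. Since $\lambda-\log\lambda\ge\lambda/2$, we have $\operatorname{tr}M\le2(\Psi(I)+d)$.
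- The term $\log\det M_\sigma$ is affine in $\sigma$.

Hence $f'$ is $D$-Lipschitz, with $D=n\kappa(1+p)+6(\Psi(I)+d)$. The step $\sigma=\eta/D$ decreases $\Psi$ by at least $\eta^2/(2D)$. Since $\Psi\ge0$, we reach $\|\Gamma\|_F\le\eta$ after polynomially many steps.

The bound on $\Psi$ keeps the logarithms of the eigenvalues of all iterates polynomially bounded. Computation with polynomially many bits therefore preserves half of each decrease.

*Step 2: the total leverage.* Assume that

$$
T\ge T_*:=\eta^{-1/2}(\eta s)^{-1/p}\,\mathrm{OPT}_p(k,m).
$$

We show that $\Phi=\sum_i\varphi(q_i)<s$. Fix an optimal solution with subspace $U$. The observations that it discards contribute at most $m$ to $\Phi$.

Let $J$ be the set of its retained observations with $\operatorname{dist}(x_i,U)^2\le\eta q_i$, and put $\Phi_J=\sum_{i\in J}\varphi(q_i)$. Since $\Gamma\preceq\eta I$, Lemma 2 applies to $M/(1+\eta)$ with $\mu=1$. It gives

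$$
(1-\eta)\kappa\Phi_J\le\frac{\kappa\Phi_J}{1+\eta}\le k+\eta\kappa\Phi_J .
$$

Using $(1-2\eta)^2\ge1-\Delta/2$ and $k/r\le1-\Delta$, we obtain

$$
\frac{\Phi_J}s\le\frac{k/r}{(1-2\eta)^2}\le\frac kr+\frac\Delta2 .
$$

Each remaining retained observation has $q_i<\operatorname{dist}(x_i,U)^2/\eta$. Together they contribute at most $\big(\mathrm{OPT}_p(k,m)/(T\sqrt\eta)\big)^p\le\eta s$. Therefore

$$
\Phi/s\le m/s+k/r+\Delta/2+\eta<1 .
$$

*Step 3: the output.* Let $S=\{i:q_i\ge T^2\}$, so that $|S|\le\Phi<s$. Let $V$ be spanned by the eigenvectors of $M$ with eigenvalues below $\eta$.

For a unit vector $v\in V$, the inequality $\Gamma\succeq-\eta I$ gives $\langle v,M^{1/2}CM^{1/2}v\rangle\ge1-2\eta$. Summing over an orthonormal basis of $V$,

$$
(1-2\eta)\dim V\le\operatorname{tr}(MC)=\kappa\Phi\le(1-2\eta)r .
$$

Thus $\dim V\le r$. Moreover, $\operatorname{dist}(x_i,V)^2\le q_i/\eta$ for all $i$, and $q_i^{p/2}=T^p\varphi(q_i)$ for $i\notin S$. Hence

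$$
\big\|(\operatorname{dist}(x_i,V))_{i\notin S}\big\|_p\le\eta^{-1/2}s^{1/p}\,T .
$$

Run the procedure for $T=2^jT_0$, $j=0,1,\dots$, where $T_0=\xi\sqrt\eta/s$. Stop once $T$ exceeds $n\sqrt B\,\eta^{-3/2}$, which is an upper bound on $T_*$. Return the best output that has $\dim V\le r$ and $|S|\le s$. One of the values of $T$ lies in $[T_*,\max(T_0,2T_*)]$, so the error is at most

$$
2(8/\Delta)^{1+1/p}\,\mathrm{OPT}_p(k,m)+\xi .
$$

*Step 4: large $p$.* If $p>p_0$, use the exponent $p_0$ instead. On $\mathbb R^n$ we have $\|\cdot\|_p\le\|\cdot\|_{p_0}\le n^{1/p_0}\|\cdot\|_p$. The resulting factor is at most

$$
2\,(8/\Delta)\,(8n/\Delta)^{1/p_0}\le2e\,(8/\Delta),
$$

because $\Delta\ge n^{-2}$. Since $2e<6$, the claim follows. ∎

**Proof of Theorem 7.** Since $1/a+1/b>1$, there is $\theta\in(0,1)$ with $a\theta<1$ and $b(1-\theta)<1$. Choose rational $\theta$ and $\eta>0$ such that

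$$
a(\theta+\eta)<1-\eta,\qquad b(1-\theta+\eta)<1-2\eta .
$$

Take a graph as in (H). By replicating vertices, we may assume that $d=|R|$ exceeds any given constant. Identify $R$ with the coordinates of $\mathbb R^d$, and let $N=\lceil d/\eta\rceil$.

For $v\in L$ with neighbors $j_1,\dots,j_D$, let $U_v=\operatorname{span}(e_{j_1},\dots,e_{j_D})$. Create the observations

$$
x_{v,t}=\sum_{l=1}^Dt^{\,l-1}e_{j_l},\qquad t=1,\dots,N .
$$

By the Vandermonde determinant, any $D$ of them span $U_v$. There are $n=N|L|$ observations, each of polynomial bit length. Put $k=\lfloor(\theta+\eta)d\rfloor$ and $m=\lfloor(1-\theta+\eta)n\rfloor$.

In the Yes case, the subspace $\sum_{v\in A}U_v$ has dimension at most $k$ and contains at least $(\theta-\eta)n$ observations. Hence $\mathrm{OPT}(k,m)=0$.

In the No case, let $V$ be any subspace with $\dim V\le\lceil ak\rceil\le(1-\eta)d$. The set $A=\{v:U_v\subseteq V\}$ has at most $\dim V$ neighbors, so $|A|<\eta|L|$. For each $v\notin A$, the subspace $V$ contains fewer than $d\le\eta N$ of the observations $x_{v,t}$. In total, $V$ contains fewer than $2\eta n$ observations. It therefore misses more than $(1-2\eta)n\ge\lceil bm\rceil$ of them. The minimum defining $\mathrm{OPT}$ is attained, so $\mathrm{OPT}(\lceil ak\rceil,\lceil bm\rceil)>0$. ∎
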